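\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsfonts,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Der}{Der}
\def\ground{\mathbf{k}}
\def\cO{\mathcal{O}}
\def\g{\mathfrak{g}}
\def\ga{\mathfrak{a}}
\def\gd{\mathfrak{d}}
\def\gf{\mathfrak{f}}
\def\gm{\mathfrak{m}}

\begin{document}
\begin{abstract}
We determine how long a Lie $\infty$-algebroid has to be in order to induce a singular foliation. Every real analytic singular foliation on a compact manifold of dimension $n\geq2$ is induced by a Lie $(n-1)$-algebroid; on a surface it is therefore induced by an ordinary Lie algebroid. The bound $n-1$ is optimal for every $n$, even if smooth algebroids are allowed, and the same bound is optimal for affine varieties. The obstruction is obtained from a Koszul complex.
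\end{abstract}
\title{On the length of Lie $\infty$-algebroids inducing a singular foliation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}
A singular foliation is a locally finitely generated module of vector fields that is closed under the bracket. The image of the anchor of a Lie algebroid is an example. Whether all singular foliations arise in this way is a question of Androulidakis and Zambon \cite{AZ}; see \cite[Section 3.1]{LLR}, and \cite[Question 0.1]{LL2} for the global version. The known general results replace Lie algebroids by Lie $\infty$-algebroids. Laurent-Gengoux, Lavau and Strobl \cite{LLS} proved that a locally real analytic foliation in dimension $n$ is induced, on any relatively compact open set, by a Lie $(n+1)$-algebroid built on a resolution of the foliation. They also found an obstruction to the existence of a Lie algebroid of minimal rank, which does not apply to larger ranks. In the positive direction, even the vector fields vanishing to a given order at a point were realized by a Lie algebroid only recently, by Davis, Hung, Ko and Qi \cite{DHKQ}.

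We find the optimal length in every dimension. A real analytic foliation in dimension $n\geq2$ is induced by a Lie $(n-1)$-algebroid near any compact set, and an algebraic foliation on a smooth affine variety is so induced globally (Corollary \ref{upper}). In particular the question of Androulidakis and Zambon has a positive answer, local and global, for all analytic foliations on compact surfaces. These algebroids are in general shorter than any resolution of the foliation. No further shortening is possible: for $n\geq3$ there is an analytic foliation on the $n$-torus that is induced by no smooth Lie $(n-2)$-algebroid of any rank (Theorem \ref{torus}), and a similar example exists on affine space (Theorem \ref{poly}). For analytic germs our two bounds differ by one, and we do not decide whether the optimal length is then $n-2$ or $n-1$.

One step in the proof of the lower bounds can be phrased in terms of a result of Chuang and Lazarev \cite{CL}. They showed, by a computation in a universal perturbation algebra, that a perturbed differential is conjugate to the sum of a transferred differential and an unperturbed contractible one. We take the unperturbed differential to be multiplication by the anchor, and regard the whole Lie $\infty$-algebroid structure as the perturbation. For a short algebroid the transferred part is absent in low degrees. This forces a certain module of symmetries to be invariant under a flow that moves the singular points, which leads to a contradiction. The first term of the perturbation series is an analogue of the Gauss--Manin connection as constructed by Katz and Oda \cite{KO} and Brieskorn \cite{Br}.

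\subsection{Notation and conventions}
The ground field $\ground$ is $\mathbb R$ or $\mathbb C$, and unmarked tensor products are over $\ground$. By a \emph{ring of functions of dimension $n$} we mean one of the following:
\begin{enumerate}
\item the germs of real analytic functions along a compact semianalytic subset of a real analytic $n$-manifold;
\item the regular functions on a smooth connected affine complex variety of dimension $n$, or its local ring at a closed point;
\item the convergent or formal power series over $\ground$ in $n$ variables.
\end{enumerate}
Such a ring $R$ is Noetherian, and its localizations at maximal ideals are regular of dimension $n$ with residue field $\ground$. Its module $T$ of vector fields is finitely generated and projective, and $T^*$ is generated by the differentials $df$. Hence a vector field taking all its values in an ideal $J$ lies in $JT$. In case (1) these facts follow from Frisch's theorem \cite{Fr} and Theorems A and B \cite{Ca,Gr}. The latter also show that an analytic foliation is generated, near the compact set, by its sections along that set.

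A \emph{foliation} over $R$ is a submodule $F\subset T$ closed under the bracket. A \emph{Lie--Rinehart algebra} is an $R$-module $L$ with a $\ground$-linear Lie bracket and an $R$-linear Lie map $\rho:L\to T$, the anchor, such that $[a,fb]=f[a,b]+\rho(a)(f)b$.

A \emph{Lie $\ell$-algebroid} is a graded, finitely generated projective module $E=E_{-1}\oplus\dots\oplus E_{-\ell}$ with a square-zero derivation $Q$ of degree $1$ of $\cO:=\operatorname{Sym}_R(E^*)$, such that $\langle Qf,e\rangle=\rho(e)f$ for a linear map $\rho:E_{-1}\to T$ and all $f\in R$. Equivalently, $E$ carries brackets $l_j$ of degree $1$ satisfying the $L_\infty$ identities and the Leibniz rule \cite{LLS}. Some of the $E_{-i}$ may vanish, and a Lie $1$-algebroid is a Lie algebroid. We say that $E$ \emph{induces} the foliation $\rho(E_{-1})$. Smooth algebroids are defined in the same way, with vector bundles of finite rank.

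Section \ref{short} contains the construction of short algebroids. In Section \ref{main} we introduce the perturbed Koszul complex, prove an invariance theorem for it, and deduce the lower bounds.

\section{Construction of short algebroids}\label{short}
In this section $R$ is a ring of functions of dimension $n\geq2$ and $F$ is a foliation over $R$. A finitely generated module $M$ has \emph{depth at least two} if the local cohomology modules $H^0_\gm(M)$ and $H^1_\gm(M)$ vanish for all maximal ideals $\gm$. Projective modules have this property. By the long exact sequence, so does the kernel of any map from a module of depth at least two to a module with no non-zero submodule of finite length.

\begin{defi}
The \emph{saturation} $F^+\subset T$ is the preimage of the largest submodule of finite length in $T/F$. We write $\ga$ for the annihilator of $F^+/F$; it is an ideal of finite codimension.
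\end{defi}

\begin{prop}\label{saturation}
The module $F^+$ is a foliation of depth at least two. The ideal $\ga$ is preserved by $F$, and $F^+\cap\ga^NT\subset F$ for some $N\geq1$.
\end{prop}
\begin{proof}
The claim about depth holds because $F^+$ is the kernel of $T\to T/F^+$. For $X,Y\in F^+$ and $f,g\in\ga$ we have
\[
fg[X,Y]=[fX,gY]-X(g)fY+Y(f)gX\in F,
\]
so that $[X,Y]\in F^+$. If moreover $X\in F$, then $X(g)Y=[X,gY]-g[X,Y]\in F$, so $X(g)\in\ga$. Finally, the Artin--Rees lemma gives $F^+\cap\ga^NT\subset\ga F^+\subset F$ for large $N$.
\end{proof}

Thus $F$ is cut out of $F^+$ by conditions on finitely many jets. Imposing these conditions directly lowers the depth. We will impose them through the stabilizer of a vector in a free module instead.

\begin{theorem}\label{cover}
There is a finitely generated Lie--Rinehart algebra $L$ of depth at least two whose anchor has image $F$.
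\end{theorem}
\begin{proof}
If $F=F^+$ take $L=F$. Otherwise let $W:=R/\ga^N$, with $N$ as above, and denote reduction modulo $\ga^N$ by a bar. Let $\gf\subset\Der(W)$ be the image of $F$. It is a finite-dimensional Lie algebra and a $W$-submodule.

The algebra $S:=R\otimes W$ is free of finite rank over $R$. Let $\pi:S\to W$ be the multiplication map and $\Delta$ its kernel, which is the ideal generated by the elements $f\otimes1-1\otimes\bar f$. Choose a row vector $\varphi=(\varphi_1,\dots,\varphi_m)$ of generators of $\Delta$.

A vector field $X$ acts on $S$ through the first factor, and $R\otimes\gf$ acts on $S$ by $R$-linear derivations. The iterated semidirect product
\[
M:=\bigl(F^+\ltimes(R\otimes\gf)\bigr)\ltimes\mathfrak{gl}_m(S)
\]
is a Lie--Rinehart algebra with anchor $(X,h,a)\mapsto X$. It acts on column vectors in $S^m$ by the operators $X+h+a$, and dually on row vectors. Let $L$ be the stabilizer of $\varphi$, that is, the kernel of the $R$-linear map
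\begin{equation}\label{stab}
M\to S^m,\qquad (X,h,a)\mapsto(X+h)(\varphi)-\varphi a.
\end{equation}
Being a stabilizer, $L$ is a Lie--Rinehart subalgebra. As an $R$-module, $M$ is the sum of $F^+$ and a free module, and $S^m$ is free. Therefore $L$ has depth at least two.

It remains to compute the image of the anchor. A pair $(X,h)$ extends to an element of $L$ if and only if the derivation $X+h$ preserves $\Delta$. Write $h=\sum f_j\otimes h_j$ and put $h':=\sum\bar f_jh_j\in\gf$. Then
\[
\pi\bigl((X+h)(f\otimes1-1\otimes\bar f)\bigr)=\overline{X(f)}-h'(\bar f).
\]
So $X+h$ preserves $\Delta$ exactly when $\overline{X(f)}=h'(\bar f)$ for all $f\in R$. For $X\in F$ this holds with $h=1\otimes\bar X$. Conversely, suppose that it holds, and choose $X'\in F$ inducing $h'$. Then $X-X'$ takes its values in $\ga^N$, so it lies in $F^+\cap\ga^NT\subset F$. Hence $X\in F$.
\end{proof}

\begin{example}
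Let $R$ be a ring of power series in $y_1,\dots,y_n$ and let $F$ have finite codimension in $T$, so that $F^+=T$. We can take $m=n$ and $\varphi_i=y_i\otimes1-1\otimes\bar y_i$. The matrices $a$ map onto $\Delta^{\oplus n}$ under \eqref{stab}, and $T$ maps onto the quotient $W^n$. So \eqref{stab} is surjective, $L$ is free, and $F$ is induced by a Lie algebroid in any dimension. For $F=\gm^kT$ this recovers the existence result of \cite{DHKQ} at the level of germs.
\end{example}

We now use a theorem of Laurent-Gengoux and Louis \cite[Theorem 2.1]{LL}. It says that any free resolution $\dots\to E_{-2}\to E_{-1}\to L$ of a Lie--Rinehart algebra carries a Lie $\infty$-algebroid structure in which $l_1$ is the differential and the anchor is the composite $E_{-1}\to L\to T$.

\begin{theorem}\label{length}
Every foliation over a ring of functions of dimension $n\geq2$ is induced by a Lie $(n-1)$-algebroid.
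\end{theorem}
\begin{proof}
Take $L$ as in Theorem \ref{cover} and apply the result just quoted to a resolution $E$ by free modules of finite rank. Put $\ell=n-1$ and
\[
E':=l_1(E_{-\ell-1})\oplus E_{-\ell-1}\oplus E_{-\ell-2}\oplus\cdots.
\]
This is a subcomplex killed by the anchor. We claim that it is an ideal for all the brackets. For $j\geq2$ the degree of $l_j(a,b_2,\dots,b_j)$ is at most that of $a$, with equality only if $j=2$ and $b_2\in E_{-1}$. So the only case to check is $l_2(l_1a,b)$ with $a\in E_{-\ell-1}$ and $b\in E_{-1}$. This element equals $\pm l_1l_2(a,b)\in E'$, since $l_1b=0$.

Thus $E/E'$ inherits the brackets and the anchor, whose image is $F$. It is concentrated in degrees $-1,\dots,-\ell$, and its last term is an $(n-2)$nd syzygy of $L$. By the Auslander--Buchsbaum formula $L$ has projective dimension at most $n-2$, so this term is projective.
\end{proof}

\begin{cor}\label{upper}
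Let $n\geq2$.
\begin{enumerate}
\item A real analytic singular foliation on an $n$-manifold is induced, in a neighbourhood of any compact set, by a real analytic Lie $(n-1)$-algebroid.
\item An algebraic singular foliation on a smooth affine complex variety of dimension $n$ is induced by an algebraic Lie $(n-1)$-algebroid.
\item Real analytic singular foliations on compact surfaces, algebraic ones on smooth affine surfaces, and holomorphic germs on $\mathbb C^2$ are all induced by Lie algebroids.
\end{enumerate}
\end{cor}
\begin{proof}
For (1), enlarge the compact set to a compact semianalytic one and apply Theorem \ref{length}. The algebroid involves finitely many germs and identities, so it is defined on a neighbourhood. Its anchor generates the foliation along the compact set, hence nearby. The other statements are special cases of Theorem \ref{length}.
\end{proof}

\section{The perturbed Koszul complex}\label{main}
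\subsection{Definition and first properties}
If $\xi$ is a vector field and $I$ is an ideal, then $I\xi$ is a foliation, since $[f\xi,g\xi]=(f\xi(g)-g\xi(f))\xi$. All our examples have this form.

In this subsection and the next we make the following assumptions.
\begin{itemize}
\item The ring $R$ is $\ground[[y_1,\dots,y_n]]$ or the local ring of the variety $\mathbb C^n$ at a closed point, and $\xi\neq0$.
\item The ideal $I$ is generated by $c$ affine-linear functions that vanish at the closed point and have independent linear parts. Thus $I$ is prime and has depth $c$.
\item The foliation $I\xi$ is induced by a Lie $\ell$-algebroid with $1\leq\ell\leq c-2$.
\end{itemize}
Since $R$ is local, $\cO$ is a free graded commutative $R$-algebra on generators $u_a$ of degrees between $1$ and $\ell$. The anchor is $e\mapsto\theta(e)\xi$ for an element $\theta=\sum_{|u_a|=1}f_au_a$ whose coefficients $f_a$ generate $I$. For $f\in R$ we have
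\begin{equation}\label{anchor}
Q(f)=\xi(f)\theta,\qquad Q(\theta)=0.
\end{equation}
The second equation holds because $0=Q^2(f)=\xi(f)Q(\theta)$.

Let $\g$ be the graded Lie algebra of derivations of $\cO$. It is the free $\cO$-module on the $\partial/\partial y_i$ and the $\partial/\partial u_a$. It carries two operators of degree $1$: multiplication by $\theta$, and $\delta:=[Q,-]$. By \eqref{anchor},
\[
\theta^2=\delta^2=\theta\delta+\delta\theta=0,\qquad\delta(fY)=f\delta Y+\xi(f)\theta Y.
\]
In particular the map $\Phi:=\theta\delta:\g^0\to\g^2$ is $R$-linear.

\begin{defi}
The \emph{symbol} $\sigma(Y)\in T$ of $Y\in\g^0$ is its restriction to $R$, and $Y$ is \emph{vertical} if $\sigma(Y)=0$. The elements of $Z:=\ker\Phi$ are called \emph{relative symmetries}.
\end{defi}

\begin{prop}\label{first}\
\begin{enumerate}
\item The complex $(\g,\theta)$ has no cohomology in degrees $\leq1$.
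\item Let $Y\in Z$ and $v=\sigma(Y)$. Then $v(I)\subset I$, and there is $h\in R$ such that
\[
(\delta Y)(f)=([\xi,v]-h\xi)(f)\,\theta\quad\text{for all }f\in R.
\]
\end{enumerate}
\end{prop}
\begin{proof}
Let $\Lambda\subset\cO$ be the exterior algebra on the generators of degree $1$. Then $(\Lambda,\theta)$ is the Koszul complex of the $f_a$, so $H^j(\Lambda)=0$ for $j<c$ \cite[Theorem 17.4]{Eis}. The complex $(\g,\theta)$ is a direct sum of copies of $\Lambda$ generated in degrees $\geq-\ell$. Its cohomology therefore lies in degrees $\geq c-\ell\geq2$, which proves (1).

For (2) we compute:
\[
(\delta Y)(f)=Q(v(f))-Y(\xi(f)\theta)=[\xi,v](f)\,\theta-\xi(f)Y(\theta).
\]
Multiplying by $\theta$ and choosing $f$ with $\xi(f)\neq0$, we get $\theta\,Y(\theta)=0$. Since $H^1(\Lambda)=0$, it follows that $Y(\theta)=h\theta$ for some $h\in R$. This gives the stated formula. Moreover $Y(\theta)=\sum v(f_a)u_a+\sum f_aY(u_a)$, and reducing modulo $I$ shows that $v(f_a)\in I$.
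\end{proof}

\subsection{Gauge equivalence and the invariance theorem}
We recall the result of Chuang and Lazarev \cite[Section 3.4]{CL}. An \emph{abstract Hodge decomposition} of a complex $(V,d)$ is a pair of operators $s,t$ of degrees $-1,0$ with
\[
s^2=st=ts=0,\qquad t^2=t,\qquad dt=td,\qquad sd+ds=1-t.
\]
Let $x$ be an operator of degree $1$ such that $(d+x)^2=0$ and the inverses $\alpha=(1+sx)^{-1}$ and $\beta=(1+xs)^{-1}$ exist. Then $\gamma:=(1+t-\alpha t)\beta$ is invertible and
\begin{equation}\label{gauge}
\gamma(d+x)=(d+tx\alpha t)\gamma.
\end{equation}

The field $\xi$ need not preserve $I$, so by Proposition \ref{first} it need not be the symbol of a relative symmetry. Nevertheless it acts on these symbols.

\begin{theorem}\label{invariance}\
\begin{enumerate}
\item The module $\mathcal N:=\sigma(Z)+R\xi$ satisfies $[\xi,\mathcal N]\subset\mathcal N$.
\item If $g\in R$ and $gT\subset\mathcal N$, then $\xi^j(g)\in I$ for all $j\geq0$.
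\end{enumerate}
\end{theorem}
\begin{proof}
Choose a $\ground$-linear Hodge decomposition of $(\g,\theta)$ in which $t$ projects onto a space of representatives of the cohomology. By Proposition \ref{first}, $t=0$ in degrees $\leq1$. Let $z$ be a formal variable of degree $0$, and put
\[
V^j:=\g^j[[z]],\qquad d:=\theta,\qquad x:=z\delta.
\]
Then $(d+x)^2=0$, and $\alpha$ and $\beta$ exist as power series in $z$. On $V^0$ and $V^1$ the identity \eqref{gauge} reads $\gamma(d+x)=d\gamma$. Since $(V,d)$ is exact in degree $1$, so is $(V,d+x)$. Explicitly, a cocycle $C\in V^1$ is the coboundary of $\gamma^{-1}s\gamma C$.

Let $Y\in Z$. Then $(\theta+z\delta)(\theta Y)=-z\Phi(Y)=0$, and so
\[
\theta Y=(\theta+z\delta)(Y_0+zY_1+z^2Y_2+\cdots)
\]
for some $Y_j\in\g^0$. Comparing coefficients gives $\theta Y_0=\theta Y$ and $\delta Y_j=-\theta Y_{j+1}$. The first equation, evaluated on functions, shows that $\sigma(Y_0)=\sigma(Y)$. The second shows that every $Y_j$ lies in $Z$. Evaluating $\delta Y_0=-\theta Y_1$ on functions and using Proposition \ref{first}, we obtain
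\[
[\xi,\sigma(Y)]=h\xi-\sigma(Y_1)\in\mathcal N.
\]
Since also $[\xi,R\xi]\subset R\xi$, this proves (1).

Let $J$ be the ideal of all $g$ with $gT\subset\mathcal N$. The identity $\xi(g)v=[\xi,gv]-g[\xi,v]$ and (1) show that $\xi(J)\subset J$. So it suffices to prove that $J\subset I$. Choose $q_1,q_2\in I$ and $v_1,v_2\in T$ such that $(v_i(q_j))$ is the identity matrix. For $g\in J$ write $gv_i=v_i'+a_i\xi$ with $v_i'\in\sigma(Z)$. The fields $v_i'$ preserve $I$, so $g$ times the identity matrix is congruent to $(a_i\xi(q_j))$ modulo $I$. The latter matrix has zero determinant. Hence $g^2\in I$, and $g\in I$ as $I$ is prime.
\end{proof}

\subsection{Relative symmetries away from the singular locus}\label{split}
To apply Theorem \ref{invariance} we need a supply of relative symmetries. The following computation will be used over two coefficient rings $A$: the fraction field of $R$, and the smooth functions on a small open set on which $\xi$ and $\theta$ do not vanish. The definitions of $\theta,\g$ and $\Phi$, and the equations \eqref{anchor}, make sense in both cases.

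Over $A$ we can take $\theta$ as one of the generators. Thus $\cO=(A\otimes B)\oplus\theta(A\otimes B)$, where $B$ is the free graded commutative $\ground$-algebra on the remaining generators. These have positive degree, so the space $\gd^j$ of derivations of $B$ of degree $j$ is finite-dimensional. The group $G$ of graded automorphisms of $B$ is a linear algebraic group, Zariski open in an affine space. It has Lie algebra $\gd^0$ and acts on $\gd^1$ by conjugation.

On $A\otimes B$ we can write $Q=\mu+\theta(\xi+a)$ with $\mu\in A\otimes\gd^1$ and $a\in A\otimes\gd^0$. Here vector fields act on the coefficients. The coefficient of $\theta$ in the equation $Q^2=0$ gives
\begin{equation}\label{flat}
\xi(\mu)+[a,\mu]=0.
\end{equation}
Given a vector field $v$ and $b\in A\otimes\gd^0$, let $Y$ be the derivation that equals $v+b$ on $A\otimes B$ and kills $\theta$. Then $\delta Y$ kills $\theta$ and equals $[\mu,v+b]+\theta[\xi+a,v+b]$ on $A\otimes B$. Therefore
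\begin{equation}\label{lift}
\sigma(Y)=v,\qquad\Phi(Y)=-\theta\,\bigl(v(\mu)+[b,\mu]\bigr).
\end{equation}
So $v$ is the symbol of a relative symmetry as soon as $v(\mu)$ is tangent to the $G$-orbit of $\mu$. By \eqref{flat} this orbit is constant along $\xi$. If the trajectories of $\xi$ are dense in a suitable sense, the orbit will be constant in every direction.

\subsection{Foliations on tori}
Let $\xi$ be a constant vector field on $\mathbb T^n=\mathbb R^n/\mathbb Z^n$ whose components are linearly independent over $\mathbb Q$. Let $\gm_p$ be the ideal of functions vanishing at the origin $p$. The foliation $\gm_p\xi$ is generated by the $2n$ analytic vector fields $\sin(2\pi y_i)\,\xi$ and $(1-\cos(2\pi y_i))\,\xi$.

\begin{theorem}\label{torus}
For $n\geq3$ the foliation $\gm_p\xi$ on $\mathbb T^n$ is not induced by any smooth Lie $(n-2)$-algebroid. Hence the bound $n-1$ in Corollary \ref{upper}(1) is optimal.
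\end{theorem}
\begin{proof}
Suppose that such an algebroid exists. Then $\theta$ is a section of $E_{-1}^*$ whose coefficients generate $\gm_p$, and $\Phi$ is a map of vector bundles. Let $\Phi'$ be its restriction to the vertical derivations. The half-trajectory $\Gamma=\{p+\tau\xi:\tau>0\}$ is dense and does not contain $p$.

We first show that $\Phi$ and $\Phi'$ have the same rank at each point of $\Gamma$. Near a point $q\neq p$, choose a splitting as in Section \ref{split}. The $G$-orbit of $\mu(q)$ does not depend on this choice, since it is the isomorphism class of the differential graded algebra $\cO/(\gm_q,\theta)$. By \eqref{flat} it is the same orbit $O$ for all $q\in\Gamma$. As an orbit of a real algebraic group, $O$ is an embedded submanifold that is open in its closure. Since $\Gamma$ is dense, $\mu$ takes its values in the closure of $O$, and hence in $O$ near any $q\in\Gamma$. Thus $v(\mu)(q)\in[\gd^0,\mu(q)]$ for every $v$. By \eqref{lift}, each tangent vector at $q$ is the symbol of an element of $\ker\Phi_q$. So $\Phi_q$ and $\Phi'_q$ have the same image.

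Let $r$ be the largest value of this rank on $\Gamma$. By density, all minors of $\Phi$ of size $r+1$ vanish identically. We now study the vector $m$ of minors of $\Phi'$ of size $r$, taken in local frames.

Let $e$ be a local section of $E_{-1}$, let $\iota_e$ be contraction with $e$, and put $f=\theta(e)$. The derivation $D=[Q,\iota_e]$ has degree $0$ and symbol $f\xi$. It commutes with $Q$ and satisfies $D(\theta)=\xi(f)\theta$. Hence $[D,-]$ preserves the vertical derivations, and
\[
[D,\Phi(Y)]=\Phi([D,Y])+\xi(f)\Phi(Y).
\]
In local frames this says that $f\xi(\Phi')=C_1\Phi'+\Phi'C_2$ for smooth matrices $C_1,C_2$. Consequently
\begin{equation}\label{ode}
f\,\xi(m)=Cm
\end{equation}
for a smooth matrix $C$. Near a point of $\Gamma$ we can take $f=1$. As $m$ is non-zero somewhere on $\Gamma$, uniqueness for linear differential equations shows that it is non-zero everywhere on $\Gamma$.

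Near $p$, take linear coordinates $\tau,y'_2,\dots,y'_n$ centred at $p$ with $\xi=\partial/\partial\tau$. Since $\tau\in\gm_p$, we can take $f=\tau$. On the initial segment $0<\tau\leq\epsilon$ of $\Gamma$, equation \eqref{ode} gives $|\frac{d}{d\tau}\log|m||\leq K/\tau$ for a constant $K$. Therefore $|m(\tau)|\geq|m(\epsilon)|(\tau/\epsilon)^K$, and $m$ is not flat at $\tau=0$. Thus $\Phi'$ has a minor $g$ of size $r$ with
\begin{equation}\label{nonflat}
\xi^j(g)(p)\neq0\quad\text{for some }j\geq0.
\end{equation}

Now pass to Taylor series at $p$. We obtain a Lie $(n-2)$-algebroid over $R=\mathbb R[[\tau,y'_2,\dots,y'_n]]$ inducing $I\xi$, where $I$ is the maximal ideal; so $c=n$ and Theorem \ref{invariance} applies. Let $Y\in\g^0$. Apply Cramer's rule to $\Phi(Y)$ and the $r$ columns of $\Phi'$ that occur in $g$. Since all minors of size $r+1$ vanish, this gives a vertical $Y'$ with $\Phi(gY+Y')=0$. Hence $gT\subset\sigma(Z)$. By Theorem \ref{invariance} all the $\xi^j(g)$ vanish at $p$, contradicting \eqref{nonflat}.
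\end{proof}

\begin{rem}
Near $p$ the foliation is generated by $\tau\xi$ and the $y'_i\xi$, which span an $n$-dimensional Lie algebra, and elsewhere it is regular. So it is locally induced by Lie algebra actions, whereas globally it needs the greatest length that Corollary \ref{upper} allows.
\end{rem}

\subsection{Polynomial foliations}
We finish with an algebraic version of the argument, in which density of trajectories is replaced by the absence of first integrals. The descent step in the next proof is a standard one in differential algebra, going back to Kolchin.

\begin{prop}\label{generic}
Under the assumptions of Theorem \ref{invariance}, suppose that the kernel of $\xi$ on the fraction field $A$ of $R$ is $\ground$. Then $I$ contains a non-zero ideal preserved by $\xi$.
\end{prop}
\begin{proof}
Let $O$ be the orbit of $\mu\in A\otimes\gd^1$ under the algebraic group $G_A$. It is smooth and open in its closure. As the characteristic is zero, its tangent space at $\mu$ is $[A\otimes\gd^0,\mu]$. Let $\mathcal J$ be the ideal of polynomials on $\gd^1$, with coefficients in $A$, that vanish on $O$. Since $G(\ground)$ is Zariski dense in $G_A$, a polynomial $P$ lies in $\mathcal J$ if and only if $P(\kappa\mu)=0$ for all $\kappa\in G(\ground)$.

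Write $P^\xi$ for the result of applying $\xi$ to the coefficients of $P$. For $P\in\mathcal J$ we have
\[
0=\xi\bigl(P(\kappa\mu)\bigr)=P^\xi(\kappa\mu)+dP_{\kappa\mu}\bigl(\kappa\,\xi(\mu)\bigr).
\]
The last term vanishes, because $\xi(\mu)$ is tangent to $O$ by \eqref{flat}. So $P^\xi\in\mathcal J$.

Consider the elements of $\mathcal J$ of degree at most a given bound, and take their reduced echelon basis with respect to the monomials. For a member $P$ of this basis, all the pivot coefficients of $P^\xi$ are zero, so $P^\xi=0$. Hence $\mathcal J$ is spanned by polynomials with coefficients in $\ground$. For such a polynomial and any $v\in T$ we have $dP_\mu(v(\mu))=v(P(\mu))=0$. Therefore $v(\mu)$ is tangent to $O$.

By \eqref{lift}, every $v\in T$ is the symbol of a relative symmetry defined over $A$. Since $\Phi$ is $R$-linear, we can clear denominators and find $g\neq0$ with $gT\subset\sigma(Z)$. By Theorem \ref{invariance}, the ideal generated by the $\xi^j(g)$ lies in $I$.
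\end{proof}

\begin{theorem}\label{poly}
Let $\xi=\sum_{i=1}^n\lambda_iy_i\,\partial/\partial y_i$, where the real numbers $\lambda_i$ are linearly independent over $\mathbb Q$.
\begin{enumerate}
\item Let $n\geq3$. The foliation on $\mathbb C^n$ generated by the fields $(y_i-1)\xi$ is not induced by an algebraic Lie $(n-2)$-algebroid on any Zariski neighbourhood of $(1,\dots,1)$. Hence the bound in Corollary \ref{upper}(2) is optimal.
\item Let $n\geq4$. The foliation on $\ground^n$ generated by the fields $(y_i-y_n)\xi$ is not induced near the origin by any formal, analytic or smooth Lie $(n-3)$-algebroid. Hence no length suffices for germs in all dimensions.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $R_0$ be $\ground[y_1,\dots,y_n]$ or $\ground[[y_1,\dots,y_n]]$. The monomials are eigenvectors of $\xi$ with distinct eigenvalues. So an ideal of $R_0$ preserved by $\xi$ contains all the monomials occurring in its elements. For power series this follows by working modulo each power of the maximal ideal and applying Krull's intersection theorem.

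Let $h$ be an element of the fraction field with $\xi(h)=0$. The non-zero ideal $\{g\in R_0:gh\in R_0\}$ is preserved by $\xi$, so it contains a monomial $y^\nu$. Then $y^\nu h\in R_0$ has the same eigenvalue as $y^\nu$, and so $h\in\ground$. Thus the hypothesis of Proposition \ref{generic} holds.

In case (1), let $R$ be the local ring at $(1,\dots,1)$ and $I$ its maximal ideal, so that $c=n$. In case (2), an analytic or smooth algebroid gives a formal one by Taylor expansion. So we take $R=\ground[[y_1,\dots,y_n]]$ and $I=(y_1-y_n,\dots,y_{n-1}-y_n)$, with $c=n-1$. In either case, an algebroid of length $c-2$ would give a non-zero ideal inside $I$ preserved by $\xi$. Its intersection with $R_0$ would contain a monomial. But no monomial vanishes at $(1,\dots,1)$, or identically on the line $y_1=\dots=y_n$.
\end{proof}

\end{document}
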